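\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\GL}{GL}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
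\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\Prism}{\boldsymbol{\Delta}}

\title{Crystalline Local Systems and $p$-Divisible Groups up to Blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a $\ZZ_p$-local system on a smooth quasi-compact rigid space over a $p$-adic field is the Tate module of a $p$-divisible group on some formal model if and only if it is crystalline with Hodge--Tate weights in $\{0,1\}$ at every classical point. This holds for every prime and every ramification index. For a given smooth or semistable model we determine, in terms of classical points alone, when no blow-up is needed. Both results rest on a flattening theorem for vector bundles on the punctured spectra of $A_{\inf}$, which applies to crystalline local systems of arbitrary weights.
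\end{abstract}

\tableofcontents

\section{Introduction}

Fix a complete discretely valued field $K$ of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$. Over a smooth base, our main theorem takes the following form.

\begin{thm}\label{thm:smooth}
Let $\fX$ be a smooth quasi-compact formal $\cO_K$-scheme, and let $\LL$ be a crystalline $\ZZ_p$-local system on its generic fibre with Hodge--Tate weights in $\{0,1\}$. Then $\LL$ is the Tate module of a $p$-divisible group on an admissible blow-up of $\fX$.
\end{thm}

For $\fX=\Spf\cO_K$ this is Fontaine's conjecture, proved by Breuil and Kisin. In higher dimension, the statement without the blow-up is known when the absolute ramification index $e$ of $K$ is less than $p-1$, and it is false for large $e$. Theorem~\ref{thm:smooth} puts no condition on $p$ or $e$. Its general version, Theorem~\ref{thm:main}, does not assume that a good model exists at all.

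\subsection*{Pointwise good reduction implies good reduction}

Call a $\ZZ_p$-local system $\LL$ on a rigid space \emph{pointwise crystalline} if $\LL_x[1/p]$ is a crystalline Galois representation for every classical point $x$. Call it \emph{pointwise Barsotti--Tate} if, in addition, all Hodge--Tate weights lie in $\{0,1\}$. By \cite[Corollary 2.2.6]{Ki}, the second condition means that each $\LL_x$ is the Tate module of a $p$-divisible group $\cG_x$ over $\cO_{k(x)}$. This group is unique by \cite{Ta}. We write $\BT(\fX)$ for the category of $p$-divisible groups on $\fX$.

\begin{thm}\label{thm:main}
Let $X$ be a smooth, quasi-compact and quasi-separated rigid space over $K$. The Tate module defines an equivalence of categories
\[
\varinjlim_{\fX}\ \BT(\fX)\ \xrightarrow{\ \sim\ }\ \{\text{pointwise Barsotti--Tate $\ZZ_p$-local systems on $X$}\},
\]
where $\fX$ runs through the formal models of $X$.
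\end{thm}

For schemes this gives a valuative criterion. It also gives a version of Raynaud's extension theorem \cite[Proposition 2.3.1]{Ra} over bases of any dimension.

\begin{cor}\label{cor:schemes}
Let $\cS$ be a flat $\cO_K$-scheme of finite type with smooth generic fibre, and let $G$ be a $p$-divisible group on $\cS_K$. The following are equivalent:
\begin{enumerate}
\item $G$ extends to a $p$-divisible group on a blow-up of $\cS$ with centre in the special fibre.
\item For each $n$, the group $G[p^n]$ extends to a finite locally free group scheme on such a blow-up, which may depend on $n$.
\item For each finite extension $F/K$ and each $s\in\cS(\cO_F)$, the fibre of $G$ at the generic point of $s$ extends to a $p$-divisible group over $\cO_F$.
\end{enumerate}
\end{cor}

\subsection*{$p$-divisible groups and prismatic $F$-crystals}

Moon asked which crystalline local systems with weights in $\{0,1\}$ arise from $p$-divisible groups \cite[Question 1.2]{Mo1}. The earlier results closest to ours are these:
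\begin{enumerate}
\item Over $\cO_K$ all of them do, by Breuil \cite{Br} for $p>2$ and by Kisin \cite{Ki} in general. Brinon and Trihan \cite{BrT} treated imperfect residue fields.
\item Over small smooth bases with $e<p-1$ all of them do, by Liu and Moon \cite{LM}.
\item For large $e$, purity for $p$-divisible groups fails. See the example of Raynaud, Ogus and Gabber in \cite[\S6]{dJO}, and the work of Vasiu and Zink \cite{VZ}. Such examples show that the blow-ups in Theorem~\ref{thm:smooth} and Corollary~\ref{cor:schemes} cannot be omitted \cite{Mo2,DLMS1}.
\item On a smooth formal scheme, crystalline local systems are equivalent to \emph{analytic} prismatic $F$-crystals, by Du--Liu--Moon--Shimizu \cite{DLMS1} and Guo--Reinecke \cite{GR}. These are vector bundles only away from the locus $V(p,I)$ of each prism. There is a semistable version \cite{DLMS2}, and Guo and Yang \cite{GY} showed that crystallinity can be tested at classical points.
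\item Guo \cite{Guo} attaches a reflexive prismatic $F$-crystal to a pointwise crystalline local system on any regular formal scheme. He deduces that a $p$-divisible group defined outside a subset of the special fibre of codimension at least $2$ extends exactly when this crystal is locally free.
\end{enumerate}
These results locate the obstruction in the failure of a crystal to be locally free. Theorem~\ref{thm:main} says that the obstruction can always be removed by a blow-up. The next theorem computes it from the Galois representations $\LL_x$, and so answers Moon's question on a fixed model. For $x\in\fX(\cO_{\bar K})$ let $\bar x\in\fX(\bar k)$ be its reduction, and let $\bar\cG_x$ be the special fibre of $\cG_x$ over $\bar k$.

\begin{thm}\label{thm:criterion}
Let $\fX$ be a smooth or semistable formal scheme, and let $\LL$ be a pointwise Barsotti--Tate local system on its generic fibre. Then $\LL$ is the Tate module of a $p$-divisible group on $\fX$ if and only if $\bar\cG_x\cong\bar\cG_y$ whenever $\bar x=\bar y$.

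This condition always holds if one of the two weights has multiplicity at most $1$. In particular it holds if $\LL$ has rank at most $3$.
\end{thm}

Theorem~\ref{thm:criterion-all} is a version of this criterion for arbitrary weights. The blow-up theorem has such a version as well.

\begin{thm}\label{thm:weights}
Let $\fX$ be a smooth or semistable formal scheme, $\LL$ a pointwise crystalline local system on its generic fibre, and $\cE$ the associated analytic prismatic $F$-crystal. There is an admissible blow-up $\fX'\to\fX$ with the following properties:
\begin{enumerate}
\item $\cE$ extends to an $F$-crystal in vector bundles on the perfect prismatic site of $\fX'$.
\item For every morphism $\fY\to\fX'$ with $\fY$ semistable, $\cE$ extends to a prismatic $F$-crystal in vector bundles on $\fY$.
\end{enumerate}
Moreover, there is a morphism as in (2) such that $\fY_\eta\to\fX_\eta$ is étale and surjective.
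\end{thm}

By Güthge's theorem \cite{Gu}, the object in (1) is the same thing as a $p$-adic shtuka on $\fX'$.

\subsection*{Proof strategy}

Over a perfectoid valuation ring, a vector bundle on the punctured spectrum of $A_{\inf}$ extends uniquely, by a theorem of Kedlaya. Reducing this extension to characteristic $p$ gives a lattice in the isocrystal of $\cE$. The lattice depends on the valuation ring and not only on its centre on $\fX$. We show that this dependence is the only obstruction to extending $\cE$. Here we use arc descent from a product of valuation rings together with a perfect ring, the kind of cover used in \cite[Section 4]{Gu}.

Over a product of valuation rings the lattices fit into a single family. A compactness argument on the Zariski--Riemann space then descends this family to the special fibre of one blow-up. This is the flattening theorem, Theorem~\ref{thm:flatten}. It does not use the Frobenius.

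Together with prismatic Dieudonné theory, flattening produces a $p$-divisible group on a model of an étale cover of $X$. To descend it along a Galois cover, we need the inertia groups of the model to act trivially on the fibres. The hypothesis on $\LL$ gives this only for inertia coming from classical points. We show, using alterations and a lemma of Kerz and Schmidt \cite{KS}, that all other inertia can be removed by blowing up. Deformation theory then gives the descent for all $\cG[p^n]$ at once.

\subsection*{Structure of the paper}

Section~\ref{sec:perfectoid} proves the flattening theorem. Section~\ref{sec:prismatic} applies it to prismatic $F$-crystals and proves Theorem~\ref{thm:weights}. Section~\ref{sec:model} contains the descent argument and the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:schemes}. In Section~\ref{sec:fixed} we keep the model fixed and prove Theorem~\ref{thm:criterion}.

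\subsection*{Notation and conventions}

A \emph{formal scheme} is quasi-compact, flat and of finite type over $\cO_K$. Rigid spaces are quasi-compact and quasi-separated, and are regarded as adic spaces. We use Raynaud's theory of formal models \cite{BL} freely. Local systems have constant rank, and the cyclotomic character has weight $1$. We let $C$ be the completion of $\bar K$.

An affine formal scheme $\Spf R$ is \emph{small} if it is étale over the formal spectrum of
\[
\cO_F\langle T_1,\dots,T_m,T_{m+1}^{\pm1},\dots,T_d^{\pm1}\rangle/(T_1\cdots T_m-\pi_F)
\]
for some finite extension $F/K$ with uniformizer $\pi_F$. A formal scheme is \emph{semistable} if it is covered by small opens. Smooth formal schemes are semistable, with $m=1$.

Perfectoid rings are meant in the sense of \cite{BMS}, and prisms in the sense of \cite{BS22}. For a prism $(B,I)$ put $U(B)=\Spec B\setminus V(p,I)$. For a perfectoid ring $S$ put
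\[
A_S=W(S^\flat),\qquad U_S=U(A_S),\qquad S_0=(S/p)_{\mathrm{red}},
\]
and let $\xi$ generate the kernel of $A_S\to S$. The ring $S_0$ is perfect, and $U_{S_0}=\Spec W(S_0)[1/p]$.

\section{The perfectoid side}\label{sec:perfectoid}

\subsection{Punctured crystals}

\begin{lem}\label{lem:integral}
Let $S$ be a perfectoid ring, and let $M,M'$ be finite projective $A_S$-modules. A map $M|_{U_S}\to M'|_{U_S}$ has at most one extension to a map $M\to M'$. It extends if and only if its restriction to $U_{S_0}$ carries $M\otimes W(S_0)$ into $M'\otimes W(S_0)$. If $S$ is $p$-torsion-free, it always extends.
\end{lem}

\begin{proof}
As $\Hom(M,M')$ is a summand of a free module, it suffices to consider a function $a\in\Gamma(U_S,\cO)$. Since $p$ is a non-zero divisor in $A_S$, we have $A_S\subset\Gamma(U_S,\cO)\subset A_S[1/p]$. Write $a=\sum_{j\gg-\infty}[a_j]p^j$, and let $\varpi\in S^\flat$ be the image of $\xi$.

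The function $a$ is regular on $D(\xi)$, and $\xi$ is a unit in $W(S^\flat[1/\varpi])$. Hence $a_j$ vanishes in $S^\flat[1/\varpi]$ for $j<0$. If $S$ is $p$-torsion-free, then $\varpi$ is a non-zero divisor, so $a\in A_S$. In general, if $a$ maps into $W(S_0)$, then for $j<0$ the element $a_j$ also vanishes in $S_0=S^\flat/\sqrt{(\varpi)}$. It then vanishes at every point of $\Spec S^\flat$, and so is zero because $S^\flat$ is reduced.
\end{proof}

\begin{defn}
A \emph{punctured crystal} $\cE$ on a formal scheme $\fX$ consists of vector bundles $\cE_S$ of a fixed rank on $U_S$, one for each perfectoid ring $S$ with a map $\Spf S\to\fX$, compatibly with base change. An \emph{extension} of $\cE$ is a family of finite projective $A_S$-modules $M_S$, compatible with base change, together with compatible isomorphisms $M_S|_{U_S}\cong\cE_S$.
\end{defn}

A \emph{test ring} is a $p$-adically complete valuation ring, of any rank, whose fraction field is algebraically closed of characteristic $0$. Products of test rings are perfectoid.

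\begin{thm}[{Kedlaya \cite[Theorems 2.7 and 3.8]{Ke}, Gleason \cite[Proposition 2.1.17]{Gl}}]\label{thm:KG}
If $P$ is a product of test rings, then every vector bundle of constant rank on $U_P$ is free.
\end{thm}

For a punctured crystal $\cE$ and such a ring $P$ over $\fX$, we put $M_P=\Gamma(U_P,\cE_P)$. By Lemma~\ref{lem:integral} this is a free $A_P$-module, and its formation commutes with base change between products of test rings.

\begin{lem}\label{lem:test}
\begin{enumerate}
\item Let $R$ be a $p$-torsion-free ring and $\fq$ a prime containing $p$. There is a map from $R$ to a test ring whose maximal ideal has preimage $\fq$.
\item Let $P$ be a product of test rings. Every map from $P$ to a field $\kappa$ of characteristic $p$ factors as $P\to V\to\kappa$, where $V$ is a test ring and $V\to\kappa$ is local.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a valuation ring with algebraically closed fraction field in which $p$ is neither zero nor a unit. Its $p$-adic completion is a test ring with the same residue field.

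For (1), choose a minimal prime $\mathfrak p\subset\fq$. It does not contain $p$. Dominate $(R/\mathfrak p)_\fq$ by a valuation ring of an algebraic closure of its fraction field, and complete.

For (2), the map factors through an ultraproduct of the factors of $P$. This is a valuation ring with algebraically closed fraction field in which $p\neq0$. Localize it at the kernel of the map to $\kappa$, and complete.
\end{proof}

\subsection{Lattices on the special fibre}

Let $\cE$ be a punctured crystal on $\fX$, and let $Z$ be the perfection of the special fibre of $\fX$. If $Q$ is a perfect $\FF_p$-algebra with a map $\Spec Q\to Z$, then $\cE_Q$ is a finite projective $W(Q)[1/p]$-module.

Let $Y$ be a quasi-compact, quasi-separated perfect $Z$-scheme. A \emph{lattice} in $\cE$ over $Y$ is a family of finite projective $W(Q)$-submodules $\Lambda_Q\subset\cE_Q$ with $\Lambda_Q[1/p]=\cE_Q$, one for each $\Spec Q\to Y$, compatible with base change. Recall that a map of such schemes is a \emph{v-cover} if every map from the spectrum of a valuation ring to the target lifts after an extension of valuation rings.

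\begin{lem}\label{lem:lattices}
\begin{enumerate}
\item The set of points of $Y$ at whose residue fields two given lattices differ is a quasi-compact open subset. If it is empty, the lattices are equal.
\item Let $Y'\to Y$ be a v-cover. A lattice over $Y'$ whose two pullbacks to $Y'\times_YY'$ agree comes from a lattice over $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Locally on $Y$ both lattices are free, and they differ by some $g\in\GL_n(W(Q)[1/p])$. The entries of $g$ and $g^{-1}$ have finitely many Teichmüller coefficients in negative degrees. The lattices agree at a point exactly when all these coefficients vanish there. As $Q$ is reduced, this gives (1). Part (2) follows from v-descent for finite projective $W(\cO)$-modules on perfect schemes \cite[Theorem 4.1]{BS17}.
\end{proof}

\begin{defn}
A lattice $\Lambda$ over $Z$ is \emph{adapted} if $\Lambda_{V_0}=M_V\otimes_{A_V}W(V_0)$ for every test ring $V$ with a map $\Spf V\to\fX$.
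\end{defn}

\begin{prop}\label{prop:adapted}
A punctured crystal with an adapted lattice has an extension.
\end{prop}

\begin{proof}
Let $\Lambda$ be adapted, and let $S$ be a perfectoid ring over $\fX$. For each rank one point of $\Spa(S[1/p],S)$, take the ring of integers of a completed algebraic closure of its residue field. Let $P$ be the product of these test rings. Then
\[
S\longrightarrow S'=P\times S_0
\]
is a $p$-complete arc cover of perfectoid rings. Put $M'=M_P\times\Lambda_{S_0}$. This is a finite projective $A_{S'}$-module which extends $\cE_{S'}$.

By adaptedness and Lemma~\ref{lem:test}(2), the lattices $M_P\otimes W(P_0)$ and $\Lambda_{P_0}$ agree at every point of $\Spec P_0$. Hence $M'\otimes W(S'_0)=\Lambda_{S'_0}$.

The ring $S''=S'\widehat\otimes_SS'$ is perfectoid. Both pullbacks of $M'$ to $A_{S''}$ restrict to $\cE_{S''}$ on $U_{S''}$, and both reduce to $\Lambda_{S''_0}$. By Lemma~\ref{lem:integral}, their identification over $U_{S''}$ extends to an isomorphism over $A_{S''}$. By the uniqueness in that lemma, the isomorphism is a descent datum.

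Finite projective $A_S$-modules satisfy $p$-complete arc descent \cite[Theorem 1.2]{Ito}. So $M'$ descends to a finite projective $A_S$-module $M_S$. The equalizer $A_S\to A_{S'}\rightrightarrows A_{S''}$ stays exact after inverting $p$, $\xi$ or $p\xi$. Therefore maps of vector bundles on $U_S=D(p)\cup D(\xi)$ descend along $S\to S'$, and $M_S|_{U_S}\cong\cE_S$. Restricting to the factor $S_0$ of $S'$ shows that $M_S\otimes W(S_0)=\Lambda_{S_0}$.

By Lemma~\ref{lem:integral}, these two properties determine $M_S$ up to unique isomorphism. So the modules $M_S$ are compatible with base change.
\end{proof}

\subsection{Flattening by blow-up}

\begin{thm}\label{thm:flatten}
Let $\cE$ be a punctured crystal on a formal scheme $\fX$. There is an admissible blow-up $\fX'\to\fX$ on which $\cE$ has an adapted lattice. In particular, the pullback of $\cE$ to $\fX'$ has an extension.
\end{thm}

\begin{proof}
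Let $(\fX_i)$ be the cofiltered system of admissible blow-ups of $\fX$, and let $Z_i$ be the perfection of the special fibre of $\fX_i$. Put $X=\fX_\eta$. The locally ringed space $(X,\cO_X^+)$ is the inverse limit of the $\fX_i$ \cite[Chapter II, Appendix A]{FK}.

For $x\in X$ let $k(x)^+$ be the valuation ring at $x$. It is a quotient of $\cO^+_{X,x}$. A test ring $V$ over $\fX$ determines a point $x\in X$, namely the image of the closed point of $\Spa(V[1/p],V)$, and $V$ dominates $k(x)^+$.

\emph{Step 1: a simultaneous cover of all $Z_i$.} For each $x\in X$ choose a test ring $V_x$ dominating $k(x)^+$, and put $P=\prod_xV_x$. Grouping the factors according to a finite affine cover of $\fX$, we obtain a map $\Spf P\to\fX$. In a product of test rings, every finitely generated ideal containing a power of $p$ is invertible. Hence this map lifts uniquely to each $\fX_i$, and so does the map from any test ring over $\fX$. We will use the following fact.

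\begin{itemize}
\item[$(*)$] Every test ring $V$ over $\fX$ is dominated by a test ring $V'$ such that $\Spf V'\to\fX$ factors through $\Spf P$.
\end{itemize}
Indeed, let $x$ be the point determined by $V$. The ring $V\otimes_{k(x)^+}V_x$ is $p$-torsion-free and has a prime above the maximal ideal of $V$, so Lemma~\ref{lem:test}(1) applies.

We claim that $Y=\Spec P_0\to Z_i$ is a v-cover for every $i$. It suffices to lift a valuation ring $O$ of the residue field at a point $z\in Z_i$, centred on $Z_i$. By Lemma~\ref{lem:test}(1) there is a test ring $V_1$ over $\fX_i$ whose closed point maps to $z$. Extend $O$ to a valuation ring $O'$ of the residue field of $V_1$. The preimage $V\subset V_1$ of $O'$ is a test ring over $\fX_i$, and $O'$ is a quotient of $V$. Take $V'$ as in $(*)$. The quotient of $V'$ by a prime above the kernel of $V\to O'$ is an extension of $O'$, and it gives the required lift.

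\emph{Step 2: the descent condition.} Consider the lattice $\Lambda_Y=M_P\otimes W(P_0)$ over $Y$. Let $D\subset Y\times_ZY$ be the set where its two pullbacks differ. It is a quasi-compact open subset by Lemma~\ref{lem:lattices}(1). The subschemes $Y\times_{Z_i}Y$ form a cofiltered family of closed subsets of $Y\times_ZY$. We claim that one of them does not meet $D$. By quasi-compactness, it suffices to show that a point $y$ lying in all of them is not in $D$.

Let $\kappa$ be the residue field of $y$. By Lemma~\ref{lem:test}(2), the two maps $P\to\kappa$ factor through local maps $V_1\to\kappa$ and $V_2\to\kappa$ from test rings. These induce the same $\kappa$-point of every $\fX_i$. Since $(X,\cO^+_X)=\varprojlim\fX_i$, the rings $V_1$ and $V_2$ determine the same point $x\in X$, and the two maps $k(x)^+\to\kappa$ coincide. We obtain a map
\[
V_1\otimes_{k(x)^+}V_2\longrightarrow\kappa
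\]
from a $p$-torsion-free ring. Apply Lemma~\ref{lem:test}(1) to its kernel. This gives a test ring $V'$ with two maps $P\to V'$ which induce the same map $\Spf V'\to\fX$. The closed point of $V'$ maps to $y$. Both base changes of $M_P$ to $A_{V'}$ equal $M_{V'}$. So the two pullbacks of $\Lambda_Y$ agree over the residue field of $V'$, and $y\notin D$.

\emph{Step 3: conclusion.} Choose $i$ such that $Y\times_{Z_i}Y$ does not meet $D$. By Lemma~\ref{lem:lattices}, $\Lambda_Y$ descends to a lattice $\Lambda$ over $Z_i$. Let $V$ be a test ring over $\fX_i$, and take $V'$ as in $(*)$. Both $\Lambda_{V_0}$ and $M_V\otimes W(V_0)$ pull back to $M_P\otimes W(V'_0)$. Since $\Spec V'_0\to\Spec V_0$ is surjective, they are equal. Thus $\Lambda$ is adapted, and Proposition~\ref{prop:adapted} gives the extension.
\end{proof}

\section{The prismatic side}\label{sec:prismatic}

\subsection{Analytic $F$-crystals on semistable formal schemes}

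An \emph{analytic prismatic $F$-crystal} $\cE$ on $\fX$ assigns to each prism $(B,I)$ over $\fX$ a vector bundle on $U(B)$, compatibly with base change. It comes with an isomorphism $\varphi^*\cE[1/I]\cong\cE[1/I]$. Its restriction to perfect prisms is a punctured crystal. Its base change to the rings
\[
B^{\et}=B[1/I]^\wedge_p
\]
is a Laurent $F$-crystal. By \cite[Corollary 3.8]{BS23} this is the same as a $\ZZ_p$-local system $T(\cE)$ on $\fX_\eta$, the \emph{étale realization} of $\cE$.

The same definitions apply on the logarithmic prismatic site of a semistable formal scheme \cite{DLMS2}. Forgetting log structures gives a pullback functor from crystals to log crystals, and this functor is compatible with $T$.

\begin{thm}\label{thm:input}
Let $\fX$ be semistable.
\begin{enumerate}
\item \emph{(\cite{DLMS2}, \cite[Theorem 1.1]{GY})} The functor $T$ is fully faithful on analytic log prismatic $F$-crystals on $\fX$. Its essential image contains all pointwise crystalline local systems.
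\item \emph{(\cite{DLMS1,GR}, \cite[Theorem 1.1]{GY})} If $\fX$ is smooth, the same holds for analytic prismatic $F$-crystals without log structure.
\end{enumerate}
\end{thm}

We need (2) for all semistable $\fX$. Guo \cite{Guo} proves a result of this kind for all regular formal schemes. For our case we give a short deduction from Theorem~\ref{thm:input}.

Let $\Spf R$ be small. Let $(\fS,E)$ be its Breuil--Kisin prism, so that $\fS/E=R$ and $\varphi(T_i)=T_i^p$. The completed perfection of $\fS$ is $A_S$, where $S$ is the $p$-adic completion of $R[T_1^{1/p^\infty},\dots,T_d^{1/p^\infty}]$. The map $R\to S$ is a quasi-syntomic cover. Let $B^j$ be the initial prism of the $(j+1)$-fold completed tensor product of $S$ over $R$, so that $B^0=A_S$. We use two standard facts \cite[\S7]{BS22}, \cite[\S2]{BS23}, \cite[\S3]{GR}:
\begin{itemize}
\item Prismatic crystals on $R$ are equivalent to descent data on $B^\bullet$. This holds for crystals in vector bundles, for analytic crystals and for Laurent crystals.
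\item The ring $B^j/I$ is $p$-completely flat over $R$. In particular $(p,\xi)$ is a regular sequence in $B^j$, and $\Gamma(U(B^j),\cO)=B^j$.
\end{itemize}

Put $f=\sum_{i\le m}\prod_{l\le m,\,l\neq i}T_l\in R$. This is a non-zero divisor in $R/p$, and the open subscheme $D(f)\subset\Spf R$ is smooth. For $B=B^j$, let $B_f$ be the $(p,I)$-completed localization at a lift of $f$.

\begin{lem}\label{lem:glue}
Let $B=B^j$, and let $\cH$ be a vector bundle on $U(B)$. Then
\[
\Gamma(U(B),\cH)=\cH(B^{\et})\times_{\cH(B_f^{\et})}\Gamma(U(B_f),\cH),
\]
and this group injects into $\cH(B^{\et})$.
\end{lem}

\begin{proof}
Suppose first that $\cH=\cO$. Fix $n$, and put $\bar B=B/p^n$ and $\bar B_f=B_f/p^n$. Both rings are $\xi$-torsion-free. For each $r$ the map $\bar B/\xi^r\to\bar B_f/\xi^r$ is injective, because $f$ is a non-zero divisor in $B/(p,\xi)$. Hence $\bar B[1/\xi]/\bar B\to\bar B_f[1/\xi]/\bar B_f$ is injective. This means that
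\[
\bar B=\bar B[1/\xi]\times_{\bar B_f[1/\xi]}\bar B_f\subset \bar B[1/\xi].
\]
Now pass to the limit over $n$.

In general, $U(B)$ is quasi-compact and quasi-affine, so $\cH^\vee$ has a finite presentation by trivial bundles. Dualizing gives a locally split exact sequence $0\to\cH\to\cO^a\to\cO^b$. It remains exact after any pullback, and the claim follows from the case of $\cO$.
\end{proof}

\begin{prop}\label{prop:analytic}
Let $\fX$ be semistable. The functor $T$ is fully faithful on analytic prismatic $F$-crystals on $\fX$. Its essential image contains every pointwise crystalline local system $\LL$.
\end{prop}

\begin{proof}
We may assume that $\fX=\Spf R$ is small, since full faithfulness allows us to glue. A map of local systems gives a map of Laurent $F$-crystals on $\fX$. By Theorem~\ref{thm:input}(2) it also gives a compatible map of analytic $F$-crystals on $D(f)$. These two maps glue over $U(B^0)$ by Lemma~\ref{lem:glue}. Compatibility with Frobenius and with the descent data can be checked over $(B^0)^{\et}$ and $(B^1)^{\et}$, by the same lemma. This proves full faithfulness.

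Now let $\cE^{\log}$ be the analytic log $F$-crystal on $\fX$ attached to $\LL$, and let $\cE^{\mathrm{sm}}$ be the analytic $F$-crystal on $D(f)$ attached to $\LL$. Evaluate $\cE^{\log}$ on $\fS$ with its standard log structure, and pull back along $\fS\to B^0$. We obtain a vector bundle $\cF$ on $U(B^0)$ with a Frobenius structure.

Over $(B^0)^{\et}$, the bundle $\cF$ is the value of the Laurent $F$-crystal of $\LL$. By full faithfulness in Theorem~\ref{thm:input}(1), the pullback of $\cE^{\mathrm{sm}}$ to the log site is $\cE^{\log}|_{D(f)}$. So over $U(B^0_f)$ the bundle $\cF$ is the value of $\cE^{\mathrm{sm}}$, compatibly with the previous identification.

Thus the two pullbacks of $\cF$ to $U(B^1)$ are identified over $(B^1)^{\et}$ and over $U(B^1_f)$, in compatible ways. By Lemma~\ref{lem:glue} they are identified over $U(B^1)$. The cocycle condition and the compatibility with Frobenius hold over the rings $(B^j)^{\et}$, and hence hold everywhere. This descent datum is the required crystal.
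\end{proof}

\begin{lem}\label{lem:extend}
Let $\cE$ be an analytic prismatic $F$-crystal on a semistable formal scheme. If the underlying punctured crystal has an extension, then $\cE$ extends uniquely to a prismatic $F$-crystal in vector bundles.
\end{lem}

\begin{proof}
Work on a small open. By assumption the value of $\cE$ on $B^0=A_S$ extends to a finite projective module. Since $\Gamma(U(B^j),\cO)=B^j$, this module is unique, and the descent datum extends uniquely to it. The Frobenius is unaffected, since it lives on $\Spec B^j[1/I]\subset U(B^j)$. By uniqueness the local extensions glue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Let $\cE$ be given by Proposition~\ref{prop:analytic}, and let $\fX'$ be given by Theorem~\ref{thm:flatten}. The extension on $\fX'$ inherits the Frobenius of $\cE$, which proves (1). Part (2) follows from Lemma~\ref{lem:extend}.

For the last assertion we use Hartl's theorem \cite{Ha}: every smooth rigid space admits an étale surjection from the generic fibre of a semistable formal scheme. Apply it to the generic fibres of the members of a finite affine cover of $\fX'$. Semistable formal schemes are normal, so the resulting maps to these affinoids extend to maps of formal schemes.
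\end{proof}

\subsection{Prismatic Dieudonné theory}

A prismatic $F$-crystal $\cM$ in vector bundles has \emph{height at most $1$} if $I\cM\subset\varphi_\cM(\varphi^*\cM)\subset\cM$.

\begin{thm}[Anschütz--Le Bras \cite{ALB}]\label{thm:ALB}
Let $R$ be a quasi-syntomic ring which has a quasi-syntomic cover by a perfectoid ring. The prismatic Dieudonné functor $\cG\mapsto\cM(\cG)$ is an anti-equivalence from $\BT(\Spf R)$ to prismatic $F$-crystals in vector bundles of height at most $1$. It commutes with base change, and $T(\cM(\cG))=(T_p\cG)^\vee$.
\end{thm}

This formulation is the one in \cite{IKY}. The admissibility condition of \cite{ALB} is automatic here, since it is local for the quasi-syntomic topology and always holds over perfectoid rings. The last identity comes from the natural map
\[
T_p\cG=\Hom(\QQ_p/\ZZ_p,\cG)\longrightarrow\Hom_\varphi(\cM(\cG),\cO_{\Prism}),
\]
and can be checked at geometric points; compare \cite{DLMS1}.

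\begin{prop}\label{prop:BT}
Let $\fX$ be semistable and $\LL$ pointwise Barsotti--Tate. Suppose that $\LL^\vee=T(\cM)$ for a prismatic $F$-crystal $\cM$ in vector bundles on $\fX$. Then $\LL$ is the Tate module of a $p$-divisible group on $\fX$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:ALB} it suffices to show that $\cM$ has height at most $1$ on each small open $\Spf R$. For a classical point $x\colon R\to\cO_F$, the crystals $x^*\cM$ and $\cM(\cG_x)$ have the same étale realization, so they are isomorphic. Hence $x^*\cM$ has height at most $1$.

Let $\Phi$ be either $\varphi_\cM$ or $E\varphi_\cM^{-1}$, evaluated on the covering prism $\fS$. We must show that $\Phi$ is integral. Suppose that the least $a$ for which $E^a\Phi$ is integral is positive. Then $E^a\Phi$ is a non-zero map modulo $E$, so it is non-zero at some classical point $x$ of $R[1/p]$. Extend $x$ to a map $S\to\cO_C$. Then $\Phi$ has a pole along $\xi$ after base change along $\fS\to A_S\to A_{\cO_C}$. This contradicts the bound on the height of $x^*\cM$.
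\end{proof}

Let us call a local system on a rigid space \emph{extendable} if it is the Tate module of a $p$-divisible group on some formal model.

\begin{cor}\label{cor:etale}
Let $\LL$ be a pointwise Barsotti--Tate local system on a smooth rigid space $X$. There is an étale surjection onto $X$ along which the pullback of $\LL$ is extendable.
\end{cor}

\begin{proof}
By Hartl's theorem we may assume that $X$ has a semistable model. Apply Theorem~\ref{thm:weights} to $\LL^\vee$, and then apply Proposition~\ref{prop:BT} on $\fY$.
\end{proof}

\section{Extension over a formal model}\label{sec:model}

In the first two subsections, $X$ is a smooth affinoid and $Y\to X$ is a torsor under a finite group $\Gamma$. An \emph{equivariant model} of $Y$ is the blow-up of $\Spf\cO^\circ(Y)$ in a $\Gamma$-stable open ideal. Equivariant models are cofinal among all formal models of $Y$. The \emph{inertia group} of a classical point $y\in Y$ consists of the elements of $\Gamma$ which fix $y$ and act trivially on the residue field of $\cO_{k(y)}$.

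\subsection{Inertia is detected at classical points}

The next proposition is close to two known results. Pop \cite{Po} uses alterations to approximate tame inertia elements by divisorial ones. Hübner and Temkin \cite{HT} show that a non-empty wild locus contains a divisorial point. We need tame and wild inertia together, with control of the specialization, so we give a proof. Its last step uses the following lemma.

\begin{lem}[{Kerz--Schmidt \cite[Lemma 2.4]{KS}}]\label{lem:KS}
Let $A$ be a normal excellent local ring, and let $N\subset\Spec A$ be a non-empty open subscheme. Let $N'\to N$ be an étale Galois cover of prime degree which ramifies along a codimension one component of $\Spec A\setminus N$. Then there is a one-dimensional integral closed subscheme of $\Spec A$, meeting $N$, such that the pullback of the cover to its normalization is ramified at some point.
\end{lem}

\begin{prop}\label{prop:inertia}
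Let $\fY$ be an equivariant model of $Y$, let $\Sigma$ be a locally closed subset of its special fibre, and let $1\neq\gamma\in\Gamma$ have order a power of a prime $\ell$. Suppose that every equivariant model dominating $\fY$ has a $\gamma$-fixed $\bar k$-point above $\Sigma$. Then $\gamma$ lies in the inertia group of a classical point of $Y$ which specializes into $\Sigma$.
\end{prop}

\begin{proof}
\emph{Step 1: a valuation with inertia.} By Elkik's theorems \cite[Théorèmes 5 and 7]{El}, the ring $\cO^\circ(X)$ is the completion of a finite type $\cO_K$-algebra with smooth generic fibre. After passing to an étale neighbourhood of the special fibre, the torsor $Y$ descends to that generic fibre. Normalize in the torsor and blow up the given open ideal. We find that $\fY$ is the completion of a separated flat $\cO_K$-scheme $\cY$ of finite type, with an action of $\Gamma$ that is free on $\cY_K$.

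In each equivariant model dominating $\fY$, consider the points of the fixed subscheme of $\gamma$ which lie above $\Sigma$. They form a non-empty constructible set. By compactness of the constructible topology, the inverse limit of these sets is non-empty. So there is a point $y\in Y$, specializing into $\Sigma$, such that $\gamma$ fixes $y$ and acts trivially on the residue field of $k(y)^+$.

Let $\cW\subset\cY$ be the closure of the image of $y$ in $\cY_K$. It is integral, flat over $\cO_K$ and stable under $\gamma$, and $\langle\gamma\rangle$ acts faithfully on it. The point $y$ defines a valuation $v$ of the function field $K(\cW)$ with centre in $\Sigma$, and $\gamma$ lies in the inertia group of $v$.

\emph{Step 2: a fixed point on a regular scheme.} By de Jong \cite[Theorem 5.13 and Corollary 5.15]{dJ}, there are a finite group $\Gamma'$, a surjection $\Gamma'\to\langle\gamma\rangle$ and an equivariant alteration $\cT\to\cW$ such that $\cT$ is regular and $K(\cT)^{\Gamma'}=K(\cW)^{\gamma}$. We may assume that $\Gamma'$ acts faithfully.

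Extend $v$ to $K(\cT)$. Inertia groups surject in towers of Galois extensions. So the inertia group of the extension contains a lift $\delta$ of $\gamma$, and we may take $\delta$ of $\ell$-power order. The centre of the extended valuation on $\cT$ lies in the fixed subscheme of $\delta$ and above $\Sigma$. Its closure contains a closed point $t$ with the same two properties.

Let $\kappa$ be the residue field of $t$. Replace $\cT$ by a connected component of its base change to a finite unramified extension of $\cO_K$. In this way we may assume that $\kappa$ contains all roots of unity in $\bar k$ whose order divides that of $\delta$. The component is $\delta$-stable, because $\delta$ acts trivially on $\kappa$ and therefore fixes each point above $t$.

\emph{Step 3: a divisor with inertia.} The automorphism $\delta$ acts $\kappa$-linearly on $\fm/\fm^2$, where $\fm$ is the maximal ideal of $\cO_{\cT,t}$. Its eigenvalues are powers $\zeta^{a_i}$ of a root of unity $\zeta\in\kappa$, of order $r$ say. Choose a lift $\tilde\zeta\in\cO_{\cT,t}$ of $\zeta$ and a regular system of parameters $t_1,\dots,t_s$ with
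\[
\delta(t_i)-\tilde\zeta^{a_i}t_i\in(t_1,\dots,t_{i-1})+\fm^2 .
\]
Choose integers $w_i\equiv a_i\pmod r$ with $2w_s>w_1>w_2>\dots>w_s>0$. Let $w$ be the monomial valuation with $w(t_i)=w_i$. Its graded ring is $\kappa[t_1,\dots,t_s]$.

By construction $w(\delta(t_i)-\tilde\zeta^{a_i}t_i)>w_i$. So $\delta$ preserves $w$, and it acts on the degree $j$ part of the graded ring by $\zeta^j$. The residue field of $w$ consists of ratios of homogeneous elements of equal degree. Hence $\delta$ acts trivially on it, that is, $\delta$ lies in the inertia group of $w$. This residue field has transcendence degree $s-1$ over $\kappa$, so $w$ is divisorial.

\emph{Step 4: a classical point with inertia.} Let $\Omega_0\subset\Omega_1\subset K(\cT)$ be the fixed fields of $\delta$ and $\delta^\ell$. Let $\Spec H$ be a $\delta$-stable affine neighbourhood of $t$. The restriction of $w$ to $\Omega_0$ is divisorial, and it ramifies in the degree $\ell$ extension $\Omega_1$. It is therefore given by a height one prime of a normal finite type $H^\delta$-algebra inside $\Omega_0$. Let $A$ be the localization of this algebra at a maximal ideal containing that prime. The closed point of $\Spec A$ lies above the image of $t$ in $\Spec H^\delta$.

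Apply Lemma~\ref{lem:KS} to $\Omega_1/\Omega_0$, with an open set $N$ on which $p$ is invertible and over which $\Spec H\to\Spec H^\delta$ is an étale $\langle\delta\rangle$-torsor. We obtain a discrete valuation ring of characteristic $0$ with a local map from $A$. It is essentially of finite type over $\cO_K$, and its residue field is finite over $k$. By the dimension formula it equals $\cO_F$ for a finite extension $F/K$.

The $\langle\delta\rangle$-torsor obtained over $F$ has a ramified quotient of degree $\ell$. So its inertia group surjects onto $\langle\delta\rangle/\langle\delta^\ell\rangle$, and is therefore all of $\langle\delta\rangle$. Thus the torsor is a totally ramified extension $F'/F$. As $H$ is integral over $H^\delta$, we obtain a $\delta$-equivariant map $\Spec\cO_{F'}\to\Spec H$. It sends the closed point to $t$, because $t$ is the only point above its image in $\Spec H^\delta$. The composite $\Spec\cO_{F'}\to\cY$ defines the required classical point.
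\end{proof}

\subsection{Galois descent}

\begin{lem}\label{lem:descent}
Let $\cG$ be a $\Gamma$-equivariant $p$-divisible group on an equivariant model $\fY$. Suppose that for each $z\in\fY(\bar k)$ the stabilizer $\Gamma_z$ acts trivially on the fibre $\cG_z$. Then $\cG$ descends to the formal model $\fY/\Gamma$ of $X$.
\end{lem}

\begin{proof}
Since $\fY$ is projective over an affine formal scheme, it is covered by $\Gamma$-stable affine opens $\Spf B$. Put $A=B^\Gamma$, and let $H_n$ be the Hopf algebra of $\cG[p^n]$ over $B$. It suffices to show that $H_n^\Gamma$ is finite projective over $A$ and that $H_n^\Gamma\otimes_AB=H_n$. Then the Hopf algebra structures and the transition maps descend as well.

Invariants commute with flat base change. So we may replace $A$ by the completion $A'$ of its strict henselization at a closed point. Then $B\otimes_AA'=\prod_zB_z$, where $z$ runs through one $\Gamma$-orbit in $\fY(\bar k)$. Each $B_z$ is a complete local ring with residue field $\bar k$, and $B_z^{\Gamma_z}=A'$.

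The group $\cG|_{B_z}$ is a deformation of $\cG_z$. It is classified by a local map $\rho$ from the universal deformation ring of $\cG_z$ to $B_z$ \cite[Corollaire 4.8]{Il}. For $\gamma\in\Gamma_z$, the equivariant structure is an isomorphism $\gamma^*\cG\cong\cG$ which is the identity on $\cG_z$. Hence $\gamma\circ\rho=\rho$.

So $\rho$ takes values in $A'$, and it defines a $p$-divisible group $\cG'$ over $A'$ with $\cG'\otimes B_z\cong\cG|_{B_z}$. This isomorphism is $\Gamma_z$-equivariant, because deformations of $p$-divisible groups have no non-trivial automorphisms. It follows that $\cG$ is equivariantly the pullback of $\cG'$ to $\prod_zB_z$. In particular $H_n^\Gamma\otimes_AA'$ is the Hopf algebra of $\cG'[p^n]$. This proves both claims, and it shows that the descended system is a $p$-divisible group.
\end{proof}

We will use Tate's theorem \cite[Theorem 4]{Ta} in the following form: the functor $T_p$ is fully faithful on $\BT(\fX)$ for every normal formal scheme $\fX$.

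\begin{prop}\label{prop:galois}
Let $\LL$ be a pointwise Barsotti--Tate local system on $X$. If $\LL|_Y$ is extendable, then so is $\LL$.
\end{prop}

\begin{proof}
Let $\cG$ be a $p$-divisible group with Tate module $\LL|_Y$ on the normalization of an equivariant model. By Tate's theorem the action of $\Gamma$ on $\LL|_Y$ extends to $\cG$. After pulling back, we may assume that $\cG$ is a $\Gamma$-equivariant $p$-divisible group on an equivariant model $\fY$.

Let $\gamma\in\Gamma$ be a non-trivial element of prime power order. On the fixed subscheme of $\gamma$ in the special fibre, $\gamma$ is an automorphism of $\cG$. Let $\Sigma_\gamma$ be the set of points of this subscheme at which the automorphism is not the identity. It is open in the fixed subscheme.

Let $y\in Y$ be a classical point whose inertia group contains $\gamma$, and let $x\in X$ be its image. By Tate's theorem, the pullback of $\cG$ to $\cO_{k(y)}$ is $\cG_x\otimes\cO_{k(y)}$, with $\gamma$ acting through the second factor. So $\gamma$ acts trivially on its special fibre, and $y$ does not specialize into $\Sigma_\gamma$.

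By Proposition~\ref{prop:inertia}, some equivariant model dominating $\fY$ has no $\gamma$-fixed $\bar k$-point above $\Sigma_\gamma$. Choose an equivariant model $\fY'$ which dominates these models for all $\gamma$. For $z\in\fY'(\bar k)$, every element of $\Gamma_z$ of prime power order acts trivially on $\cG_z$. Such elements generate $\Gamma_z$. By Lemma~\ref{lem:descent}, $\cG$ descends to $\fY'/\Gamma$. The descended group has Tate module $\LL$, because $Y\to X$ is a $\Gamma$-torsor.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Tate modules of $p$-divisible groups on formal models are pointwise Barsotti--Tate, because every classical point extends to an $\cO_{k(x)}$-point of the model. Normal models are cofinal, so the functor is fully faithful by Tate's theorem. It remains to show that every pointwise Barsotti--Tate local system $\LL$ is extendable.

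Extendability is preserved by pullback. It is also local for the analytic topology. Indeed, suppose that $X$ is a finite union of quasi-compact opens $X_j$ and that $\LL$ extends over a model $\fX_j$ of $X_j$. There is a normal model of $X$ covered by open subschemes which are models of the $X_j$ and dominate the $\fX_j$. The $p$-divisible groups on these subschemes glue by Tate's theorem.

So fix a point $x\in X$. By Corollary~\ref{cor:etale} there is an étale surjection $X_1\to X$ such that $\LL|_{X_1}$ is extendable. Choose $x_1\in X_1$ above $x$. By \cite[Lemma 2.2.8]{Hu}, after shrinking $X$ to a connected affinoid neighbourhood of $x$, some quasi-compact open neighbourhood of $x_1$ embeds as an open subspace into a connected finite étale cover of $X$. Let $Y\to X$ be a Galois closure of that cover, with group $\Gamma$.

Then $\LL$ is extendable on a quasi-compact open subspace $Y_1\subset Y$ whose image in $X$ contains $x$. This image is open. Shrinking $X$ once more, we may assume that the $\Gamma$-translates of $Y_1$ cover $Y$. Hence $\LL|_Y$ is extendable. By Proposition~\ref{prop:galois}, $\LL$ is extendable on a neighbourhood of $x$.
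\end{proof}

Theorem~\ref{thm:smooth} follows, since crystalline local systems are pointwise crystalline, and every formal model of $\fX_\eta$ is dominated by an admissible blow-up of $\fX$.

\begin{proof}[Proof of Corollary~\ref{cor:schemes}]
Clearly (1) implies (2). Every $\cO_F$-point of $\cS$ lifts to each blow-up with centre in the special fibre. So (2) implies (3) by \cite[Proposition 2.3.1]{Ra}.

Assume (3). Then $T_pG$ is pointwise Barsotti--Tate on the generic fibre of the $p$-adic completion of $\cS$. By Theorem~\ref{thm:main} it extends to a $p$-divisible group $\cG$ on an admissible blow-up of this completion. That blow-up is the completion of a blow-up $\cS'\to\cS$ with centre in the special fibre. By formal gluing of finite locally free algebras, the groups $G[p^n]$ and $\cG[p^n]$ glue over $\cS'$, compatibly in $n$. This gives (1).
\end{proof}

\section{Keeping the model fixed}\label{sec:fixed}

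Let $\fX$ be semistable, $\LL$ a pointwise crystalline local system on $\fX_\eta$, and $\cE$ the analytic prismatic $F$-crystal of Proposition~\ref{prop:analytic}. For $z\in\fX(\bar k)$, the value of $\cE$ at $z$ is an $F$-isocrystal $\cE_z$ over $\bar k$.

Let $x\in\fX(\cO_{\bar K})$, defined over $\cO_F$. By \cite{BS23}, the representation $\LL_x$ is the étale realization of a unique prismatic $F$-crystal in vector bundles on $\cO_F$. Let $N_x$ be its value on the prism $(W(\bar k),p)$. This is a free $W(\bar k)$-module with a Frobenius defined after inverting $p$, and it depends only on $\LL_x$. By full faithfulness, the analytic restriction of that crystal is $x^*\cE$. Hence
\[
N_x=M_{\cO_C}\otimes_{A_{\cO_C}}W(\bar k)\subset\cE_{\bar x},
\]
where $\cO_C$ is regarded as a test ring over $\fX$ by means of $x$.

\begin{thm}\label{thm:criterion-all}
The following are equivalent:
\begin{enumerate}
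\item $\LL$ is the étale realization of a prismatic $F$-crystal in vector bundles on $\fX$.
\item The isomorphism class of $(N_x,\varphi)$ depends only on $\bar x$.
\item For each $z\in\fX(\bar k)$, the pairs $(N_x,\varphi)$ with $\bar x=z$ fall into finitely many isomorphism classes.
\end{enumerate}
\end{thm}

\begin{proof}
If (1) holds, then $N_x$ is the value of the crystal at $\bar x$. So (1) implies (2), and (2) implies (3).

Assume (3). Let $\fX'\to\fX$ and the adapted lattice $\Lambda'$ be given by Theorem~\ref{thm:flatten}. Let $Z'\to Z$ be the map of perfected special fibres. Fix $z\in Z(\bar k)$. The fibre $Z'_z$ is connected by Zariski's main theorem, since $\fX$ is normal. Each point $z'\in Z'_z(\bar k)$ is the reduction of some $x\in\fX'(\cO_{\bar K})=\fX(\cO_{\bar K})$, by flatness. Adaptedness gives $\Lambda'_{z'}=N_x$. So the lattices $\Lambda'_{z'}\subset\cE_z$ fall into finitely many isomorphism classes.

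We claim that there are only finitely many of these lattices. Fix one of them and call it $\Lambda_1$. By quasi-compactness of $Z'_z$, all of them lie between $p^a\Lambda_1$ and $p^{-a}\Lambda_1$ for some $a$. Those isomorphic to $\Lambda_1$ have the form $g\Lambda_1$, where $g$ lies in the set
\[
\{g\in\Aut(\cE_z,\varphi): p^ag\text{ and }p^ag^{-1}\text{ lie in }\End(\Lambda_1,\varphi)\}.
\]
The ring $\End(\Lambda_1,\varphi)$ is an order in the finite-dimensional $\QQ_p$-algebra $\End(\cE_z,\varphi)$. So this set is compact, and the stabilizer of $\Lambda_1$ in $\Aut(\cE_z,\varphi)$ is open. The claim follows.

By Lemma~\ref{lem:lattices}(1), each of these finitely many lattices is attained on a closed subset of $Z'_z$. As $Z'_z$ is connected, only one of them occurs. Hence the two pullbacks of $\Lambda'$ to $Z'\times_ZZ'$ agree at all $\bar k$-points. They are therefore equal, again by Lemma~\ref{lem:lattices}(1).

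The map $Z'\to Z$ is the perfection of a proper surjection, so it is a v-cover. Thus $\Lambda'$ descends to a lattice over $Z$. This lattice is adapted, because every test ring over $\fX$ lifts to $\fX'$. Proposition~\ref{prop:adapted} and Lemma~\ref{lem:extend} now give (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
If $\LL=T_p\cG$ for a $p$-divisible group $\cG$ on $\fX$, then $\bar\cG_x$ is the fibre of $\cG$ at $\bar x$. So the condition is necessary.

Conversely, apply the constructions above to $\LL^\vee$. Then $N_x$ is the value of $\cM(\cG_x)$ on $W(\bar k)$, which is the Dieudonné module of $\bar\cG_x$ up to a Frobenius twist. So the condition in Theorem~\ref{thm:criterion} is condition (2) of Theorem~\ref{thm:criterion-all}. That theorem and Proposition~\ref{prop:BT} produce the $p$-divisible group.

Finally, if $\bar x=\bar y$, then $N_x$ and $N_y$ are lattices in the same isocrystal. So $\bar\cG_x$ and $\bar\cG_y$ are always isogenous. If one of the weights has multiplicity at most $1$, then these groups, or their duals, have dimension at most $1$. A $p$-divisible group of dimension at most $1$ over $\bar k$ is determined up to isomorphism by its dimension, its height and the height of its étale part. These are isogeny invariants, so $\bar\cG_x\cong\bar\cG_y$.
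\end{proof}

\end{document}
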